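\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\Ld}{L^{\div}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\inn}{\operatorname{inn}}
\newcommand{\rank}{\operatorname{rank}}

\title{\bf Complexity and Division-Free Complexity \\ of Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compare the number of nonscalar operations needed to evaluate a polynomial with and without divisions. Strassen showed in 1973 that, over an infinite field, divisions can be removed at the cost of a factor depending only on the degree $d$. His method gives the factor $O(d)$. We prove that this order of growth is optimal: over every field, a single division can save a factor arbitrarily close to $(d-2)/3$. We then turn to bilinear forms with coefficients in a polynomial ring. We give explicit forms whose multiplicative complexity exceeds their rank by an arbitrarily large factor, even when many copies are computed together. We also show that division by the constant two can save an unbounded factor for cubic forms with integer coefficients.
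\end{abstract}

\section{Introduction}

A circuit of length $s$ over a field $k$ is a sequence of rational functions $g_1, \ldots, g_s$ in some variables, each of the form
$$ g_j = u_j v_j \qquad \text{or} \qquad g_j = u_j / v_j . $$
Here $u_j$ and $v_j$ are $k$-linear combinations of $1$, the variables, and $g_1, \ldots, g_{j-1}$, and every divisor is non-zero. The circuit computes each linear combination of $1$, the variables, and $g_1, \ldots, g_s$. Additions and multiplications by constants are therefore free. This is the nonscalar model, a standard setting for lower bounds in algebraic complexity~\cite{BCS}.

The {\em complexity} $\Ld(f)$ of a polynomial $f$ is the least length of a circuit that computes it. The {\em division-free complexity} $L(f)$ is the least length when only multiplications are used. Clearly $\Ld(f) \leq L(f)$. Divisions appear in familiar algorithms whose output is a polynomial, as the next two examples show.

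\begin{example}[The power $x^{31}$]
Five squarings and one division compute $x^{31} = x^{32}/x$, while the shortest addition chain for $31$ has length seven. For powers the saving is at most a factor of two, since $\log_2 n \leq \Ld(x^n) \leq L(x^n) \leq 2 \log_2 n$.
\end{example}

\begin{example}[The determinant]
Gaussian elimination divides by its pivots. Much work has gone into finding division-free algorithms of comparable cost, see~\cite{KV}. That work compares upper bounds, and does not show that the divisions are needed.
\end{example}

Division-free circuits can be evaluated at every input and over every commutative algebra, so it is natural to ask what it costs to avoid divisions. We measure the cost by
$$ \Delta_k(d) = \sup \left\{ \frac{L(f)}{\Ld(f)} \; : \; 2 \leq \deg f \leq d \right\} , $$
where $f$ ranges over polynomials in any number of variables. For infinite fields, Strassen~\cite{S} proved that $\Delta_k(2) = 1$ and that $\Delta_k(d)$ is finite for all $d$. Combined with fast inversion of power series~\cite{Ku,Si}, his argument gives $\Delta_k(d) = O(d)$.

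Later work has treated division by polynomials of low degree~\cite{DJPS}, and has shown that the optimal circuits for certain bilinear maps contain no divisions~\cite{Sp}. When subtraction is forbidden, divisions can give an exponential saving~\cite{FGK}. For unrestricted circuits, we know of no published lower bound on $\Delta_k(d)$ that grows with $d$. One difficulty is that the usual lower bounds, such as the degree bound and the count of parameters, hold with divisions too.

\bigskip

In this article we determine the order of growth of $\Delta_k(d)$.

\begin{theorem} \label{main}
For every field $k$ and every $d \geq 3$, we have $\Delta_k(d) \geq (d-2)/3$. The bound is approached by circuits with a single division. Hence $\Delta_k(d) = \Theta(d)$ for every infinite field.
\end{theorem}

The saving can also be expressed in terms of the length of the circuit.

\begin{corollary} \label{length}
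Over every field there are polynomials $f$ with $\Ld(f) \leq s$ and $L(f) = \Omega(s \log s / \log \log s)$, for arbitrarily large $s$.
\end{corollary}

The one division is by a power of a variable. We therefore obtain a lower bound for the complexity of factors, for which upper bounds are given in~\cite{Bu,K}. The hard factors found by Lipton and Stockmeyer~\cite{LS} are univariate, so they give a ratio of at most $O(\sqrt{d})$.

\begin{corollary} \label{factor}
For every field, every $d \geq 3$ and every $\varepsilon > 0$, there is a polynomial $f$ with $3 \leq \deg f \leq d$, and a variable $t$, such that $L(f) \geq \left( \frac{d-2}{3} - \varepsilon \right) L(t^{d-3} f)$.
\end{corollary}

There is a parallel question for a bilinear form $x^{\top} M y$ whose matrix has entries in a polynomial ring $P$, when operations inside $P$ are free. Without divisions in $P$, the least number of products of linear forms that sum to it is the {\em inner rank} $\inn(M)$. This is the least $q$ such that $M = XY$ for matrices $X$ and $Y$ over $P$, where $X$ has $q$ columns. With divisions, the least number is the rank of $M$ over the fraction field. Grigoriev~\cite{G} showed that the two numbers agree when $P$ has at most two variables, and that in general their difference is unbounded. If the entries are forms of degree $d$, their ratio is at most $d+1$~\cite{EGOW}. We show that it has no absolute bound, even for direct sums of many copies of $M$.

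\begin{theorem} \label{bilinear}
Let $k$ have characteristic zero. For every $d \geq 1$ there is an explicit non-zero matrix $M$ of forms of degree $d$ such that, for all $e \geq 1$,
$$ \inn(M \otimes I_e) \geq \frac{\sqrt{d}}{2} \, \rank(M \otimes I_e) . $$
\end{theorem}

We also consider circuits over the integers, where the only divisions in question are by constants. Here an unbounded saving already occurs in degree three.

\bigskip

Our main tool is {\em substitution}. Replacing a variable by a constant turns a division-free circuit into a division-free circuit of the same length, and so does applying a ring homomorphism to its constants. The same operations can destroy a circuit with divisions, because a divisor may become zero. We build a polynomial $f$ that is cheap to compute if we may divide by $t$, and whose restriction to $t = 0$ is expensive. The coefficients of $f$ are chosen by counting parameters, so the polynomials in Theorem~\ref{main} are not explicit.

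The article has three further sections. Section~\ref{polys} contains the proofs of Theorem~\ref{main} and its two corollaries. Section~\ref{bilin} contains the proof of Theorem~\ref{bilinear}. Section~\ref{integers} treats circuits over the integers.

\section{Divisions for polynomials} \label{polys}

We begin with two facts that go back to Strassen~\cite{S}. We include their short proofs, to fix the constants. The first is the upper bound in Theorem~\ref{main}.

\begin{theorem}[Elimination of divisions, \cite{S,Si,Ku}] \label{strassen}
Let $k$ be infinite, and let $f$ have degree at most $d$. Then $L(f) \leq 15 d \, \Ld(f)$.
\end{theorem}

\begin{proof}
Translating the variables is free. We may therefore assume that, in an optimal circuit for $f$, every $g_j$ is defined at the origin and no divisor vanishes there. Multiply all variables by a new indeterminate $\tau$. Each $g_j$ becomes a power series in $\tau$, with polynomial coefficients and with constant term in $k$. We compute these series modulo $\tau^{d+1}$. Then $f$ is the sum of the coefficients of its series.

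By evaluation and interpolation, a product of two polynomials of degree less than $n$ in $\tau$ costs $2n-1$ multiplications. If $w \equiv 1/v$ modulo $\tau^n$, then $2w - vw^2 \equiv 1/v$ modulo $\tau^{2n}$, and this step costs fewer than $6n$ multiplications. Summing over the powers of two $n \leq d$ shows that an inversion costs fewer than $12d$. Each step of the original circuit thus costs at most $12d + (2d+1) \leq 15d$.
\end{proof}

\begin{lemma}[see \cite{S}] \label{cubic}
Let $F$ be a cubic form with $L(F) \leq s$, over any field. Then the first partial derivatives of $F$ all lie in the span of $3s$ products of two linear forms.
\end{lemma}

\begin{proof}
Let $g_j = u_j v_j$ be the steps of a circuit for $F$. Let $p_j$ and $p_j'$ be the linear parts of $u_j$ and $v_j$, and let $I$ be the ideal generated by the quadrics $p_j p_j'$. We claim that the parts of $g_j$ of degrees two and three lie in $I$. By induction this holds for $u_j$ and $v_j$. Expanding $u_j v_j$ into products of homogeneous parts, every term of degree two or three is either $p_j p_j'$ or contains a part of $u_j$ or $v_j$ of degree two or three. This proves the claim.

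Hence $F \in I$, and $F = \sum_{j=1}^s p_j p_j' p_j''$ for some linear forms $p_j''$. Its partial derivatives lie in the span of the products $p_j p_j'$, $p_j p_j''$ and $p_j' p_j''$.
\end{proof}

The next four subsections define the polynomial $f$, compute it with one division, choose its coefficients, and bound its division-free complexity. Throughout, $k$ is an arbitrary field.

\subsection{The polynomials}

Fix integers $\ell \geq 1$ and $E > 5\ell$. For $1 \leq i \leq \ell$, set
$$ r = E^{4\ell+2}, \qquad b_i = E^{2\ell + 2i}, \qquad a_i = \frac{r}{b_i}, \qquad c_i = E b_i . $$
The $a_i$ decrease geometrically from $a_1 = E^{2\ell}$, and the $c_i$ increase geometrically to $c_\ell = r/E$. Moreover $a_i c_m = r E^{2(m-i)+1}$. It follows that
\begin{equation} \label{sizes}
\sum_{i=1}^{\ell} a_i \leq b_1 \leq \frac{r}{E}, \qquad \sum_{i=1}^{\ell} c_i \leq \frac{2r}{E}, \qquad a_i c_m \leq \frac{r}{E} \quad \text{for } m < i .
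\end{equation}

Let $\Omega = \{0, \ldots, r-1\}$. For each $i$, division with remainder writes $\omega \in \Omega$ uniquely as
$$ \omega = \alpha_i(\omega) \, b_i + \beta_i(\omega), \qquad 0 \leq \alpha_i(\omega) < a_i, \quad 0 \leq \beta_i(\omega) < b_i . $$
We use a variable $t$ and three groups of variables,
$$ x_{i,\alpha} \ \ (0 \leq \alpha < a_i), \qquad y_\omega \ \ (\omega \in \Omega), \qquad z_{i,\gamma} \ \ (1 \leq \gamma \leq c_i), $$
where $1 \leq i \leq \ell$. A vector $w \in k^{\Omega}$ determines $\ell$ quadrics
$$ q_i(w) = \sum_{\omega \in \Omega} w(\omega) \, x_{i,\alpha_i(\omega)} \, y_\omega . $$
Take one vector $w_{m,\gamma} \in k^\Omega$ for each variable $z_{m,\gamma}$. These vectors are chosen in Lemma~\ref{choice} below. Define
\begin{equation} \label{deff}
T_{im} = \sum_{\gamma=1}^{c_m} z_{m,\gamma} \, q_i(w_{m,\gamma}), \qquad f = \sum_{1 \leq i \leq m \leq \ell} t^{m-i} \, T_{im} .
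\end{equation}
The polynomial $f$ has degree at most $\ell+2$. Its restriction to $t = 0$ is the cubic form
$$ F = T_{11} + T_{22} + \cdots + T_{\ell\ell} . $$

\subsection{A circuit with one division}

We let the same $r$ multiplications serve all the cubics $T_{im}$, and keep the cubics apart by powers of $t$. Sharing multiplications by means of a parameter is an idea from the approximate algorithms of Bini, Capovani, Romani and Lotti~\cite{BCRL} and of Sch\"onhage~\cite{Sch}. The sharing produces unwanted terms $T_{im}$ with $m < i$. By~\eqref{sizes}, these are cheap to subtract.

\begin{proposition} \label{upper}
For every choice of the vectors $w_{m,\gamma}$, we have
$$ L(t^{\ell-1} f) \leq \left( 1 + \frac{6\ell^2}{E} \right) r . $$
The only constants in the circuit are $0$, $\pm 1$ and the entries of the $w_{m,\gamma}$. One further step, a division, computes $f$.
\end{proposition}

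\begin{proof}
Compute the powers of $t$ up to $t^{\ell-1}$, using at most $\ell$ multiplications. Compute all the products $t^{\ell-i} x_{i,\alpha}$, using at most $r/E$. Next compute the $r$ products
$$ h_\omega = y_\omega \cdot \sum_{i=1}^{\ell} t^{\ell-i} x_{i,\alpha_i(\omega)} . $$
With two multiplications for each variable $z_{m,\gamma}$, so at most $4r/E$ in all, we obtain
$$ \sum_{m,\gamma} \left( t^{m-1} z_{m,\gamma} \right) \sum_{\omega \in \Omega} w_{m,\gamma}(\omega) \, h_\omega \; = \; \sum_{i,m=1}^{\ell} t^{\ell-1+m-i} \, T_{im} . $$
The terms with $i \leq m$ sum to $t^{\ell-1} f$. For $m < i$, we write
$$ T_{im} = \sum_{\alpha, \gamma} \left( x_{i,\alpha} \, z_{m,\gamma} \right) \sum_{\omega \, : \, \alpha_i(\omega) = \alpha} w_{m,\gamma}(\omega) \, y_\omega . $$
This expression costs $2 a_i c_m \leq 2r/E$ multiplications. One more gives $t^{\ell-1+m-i} T_{im}$, since the exponent lies between $0$ and $\ell-2$. Each of the $\binom{\ell}{2}$ unwanted terms can therefore be subtracted at a cost of at most $3r/E$. The total is at most
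$$ r + \left( \ell + 5 + 3 \binom{\ell}{2} \right) \frac{r}{E} \; \leq \; \left( 1 + \frac{6\ell^2}{E} \right) r . $$
Dividing by $t^{\ell-1}$, which has already been computed, gives $f$.
\end{proof}

\subsection{Choosing the coefficients}

For $1 \leq i \leq \ell$, let $\pi_i$ be the substitution
$$ x_{j,\alpha} \mapsto \begin{cases} x_{j,\alpha} & \text{if } j \leq i, \\ 0 & \text{if } j > i, \end{cases} \qquad y_\omega \mapsto y_{\beta_i(\omega)}, \qquad z_{m,\gamma} \mapsto 0 . $$
Let $\pi_0$ send all these variables to zero. Call the variables fixed by $\pi_i$ the {\em variables of level $i$}. There are $a_1 + \cdots + a_i + b_i \leq 2b_i$ of them, by~\eqref{sizes}. We need three properties of the substitutions, for $1 \leq i \leq \ell$.
\begin{enumerate}
\item[(a)] We have $\pi_{i-1} \pi_i = \pi_{i-1}$. For $i \geq 2$ this holds because $b_{i-1}$ divides $b_i$.
\item[(b)] The linear map $w \mapsto \pi_i q_i(w)$ is injective, because the $r$ monomials $x_{i,\alpha_i(\omega)} \, y_{\beta_i(\omega)}$ are distinct.
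\item[(c)] We have $\pi_{i-1} \pi_i q_i(w) = 0$ for all $w$, because $\pi_{i-1}$ sends each $x_{i,\alpha}$ to zero.
\end{enumerate}

The number $c_i$ is much larger than the number of variables of level $i$. Hence the vectors $w_{i,\gamma}$ have many more parameters than a list of $\ell r$ products of linear forms in those variables. The following lemma makes use of this, by a count in the style of Paterson and Stockmeyer~\cite{PS}. Set $\delta = 5\ell/E$, which is less than one.

\begin{lemma} \label{choice}
For each $i$ there are vectors $w_{i,1}, \ldots, w_{i,c_i} \in k^\Omega$ with the following property. Let $U$ be the span of at most $\ell r$ products of two linear forms in the variables of level $i$. If the subspace
$$ W = \{ w \in k^\Omega : \pi_i q_i(w) \in U \} $$
contains all the $w_{i,\gamma}$, then $\dim W > (1-\delta) r$.
\end{lemma}

\begin{proof}
Allowing zero forms, the space $U$ is given by a list $\lambda$ of $2\ell r$ linear forms. The list has at most $4 \ell r b_i = (4\ell/E) \, r c_i$ coefficients. Write $W(\lambda)$ for the corresponding subspace. Call a tuple of $c_i$ vectors {\em bad} if, for some $\lambda$ with $\dim W(\lambda) \leq (1-\delta) r$, all its members lie in $W(\lambda)$. We must find a tuple that is not bad. Set
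$$ D = \frac{4\ell}{E} \, r c_i + (1-\delta) \, r c_i = \left( 1 - \frac{\ell}{E} \right) r c_i \; < \; r c_i . $$
If $k$ is finite, at most $|k|^D$ of the $|k|^{r c_i}$ tuples are bad, and we are done.

Suppose that $k$ is infinite, and work over its algebraic closure. Extending the field does not change $\dim W(\lambda)$ for a list $\lambda$ defined over $k$. Consider the set of pairs consisting of a list $\lambda$ with $\dim W(\lambda) \leq (1-\delta) r$ and a tuple in $W(\lambda)^{c_i}$. It is defined by conditions on the ranks of matrices with polynomial entries, so it is constructible. Its fibers over the space of lists have dimension at most $(1-\delta) r c_i$, so its dimension is at most $D$. Its projection to the space of tuples therefore lies in a proper subvariety. Since $k$ is infinite, some tuple defined over $k$ lies outside this subvariety, and that tuple is not bad.
\end{proof}

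\subsection{Circuits without divisions}

We now apply the substitutions one after another, and show that each removes almost $r$ dimensions from a space of quadrics given by the circuit. Adding up the losses from successive substitutions is the pattern of the substitution method~\cite{P,AFT}. In its usual form, that method gains one product for each variable that is eliminated. Lemma~\ref{choice} lets us gain almost $r$ products by eliminating far fewer variables.

\begin{proposition} \label{lower}
Choose the vectors $w_{i,\gamma}$ as in Lemma~\ref{choice}. Then
$$ L(f) \geq L(F) \geq \frac{(1-\delta) \, \ell r}{3} . $$
\end{proposition}

\begin{proof}
The first inequality follows by substituting $t = 0$. Let $s = L(F)$. If $3s > \ell r$ there is nothing to prove, so assume that $3s \leq \ell r$. By Lemma~\ref{cubic}, there is a space $U$, spanned by $3s$ products of two linear forms, that contains all the derivatives
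$$ \frac{\partial F}{\partial z_{i,\gamma}} = q_i(w_{i,\gamma}) . $$
Set $U_i = \pi_i(U)$ for $0 \leq i \leq \ell$, so that $U_0 = 0$.

Fix $i \geq 1$. The space $U_i$ is spanned by at most $\ell r$ products of two linear forms in the variables of level $i$. It contains $\pi_i q_i(w_{i,\gamma})$ for every $\gamma$. By Lemma~\ref{choice}, the subspace
$$ W_i = \{ w \in k^\Omega : \pi_i q_i(w) \in U_i \} $$
has dimension greater than $(1-\delta) r$. By (a), the substitution $\pi_{i-1}$ maps $U_i$ onto $U_{i-1}$. By (c), its kernel on $U_i$ contains $\pi_i q_i(W_i)$. By (b), this last space has the same dimension as $W_i$. Hence
$$ \dim U_i \geq \dim U_{i-1} + (1-\delta) r . $$
Summing over $i$ gives $3s \geq \dim U \geq \dim U_\ell \geq (1-\delta) \ell r$.
\end{proof}

The results on polynomials follow by comparing the two propositions.

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{factor}]
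Take $\ell = d-2$, and choose the vectors in~\eqref{deff} by Lemma~\ref{choice}. Proposition~\ref{lower} shows that $F \neq 0$, so $3 \leq \deg f \leq d$. By Propositions~\ref{upper} and~\ref{lower}, both $L(f)/\Ld(f)$ and $L(f)/L(t^{d-3} f)$ are at least
$$ \frac{\ell}{3} \cdot \frac{1 - 5\ell/E}{1 + 6\ell^2/E + 1/r} . $$
This tends to $(d-2)/3$ as $E$ tends to infinity. For infinite fields, Theorem~\ref{strassen} gives the upper bound $\Delta_k(d) \leq 15d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{length}]
Take $E = 12\ell^2$ and $s = 2r$. Then $\Ld(f) \leq \frac32 r + 1 \leq s$. Since $\delta < \frac12$, we have $L(f) \geq \ell s/12$. Finally $\log r = (4\ell+2) \log (12 \ell^2)$, so $\ell = \Omega(\log s / \log \log s)$ as $\ell$ grows.
\end{proof}

\section{Divisions for bilinear forms} \label{bilin}

The polynomial~\eqref{deff} is a trilinear form with coefficients in $k[t]$. A bilinear form over $k[t]$ gains nothing from divisions in its coefficients, by the Smith normal form. Theorem~\ref{bilinear} therefore needs a different construction. Substituting constants for the variables cannot prove it, since the rank of a matrix does not increase under such a substitution. We substitute commuting nilpotent matrices instead. In this section $k$ has characteristic zero.

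\subsection{The Koszul matrix}

Let $v_{-d}, \ldots, v_d$ be a basis of $k^{2d+1}$. Let $K_a$ be the matrix of the map
$$ {\textstyle\bigwedge^d} \, k^{2d+1} \to {\textstyle\bigwedge^{d+1}} \, k^{2d+1}, \qquad u \mapsto v_a \wedge u . $$
It is square, of size $N = \binom{2d+1}{d}$. The {\em Koszul matrix} $K(\theta) = \sum_a \theta_a K_a$ has linear entries in the variables $\theta_{-d}, \ldots, \theta_d$. It represents the exterior product with a non-zero vector, so its rank is $\binom{2d}{d}$. This is a little more than half of its size. The matrix nevertheless becomes invertible when suitable non-commuting matrices replace the variables.

\begin{theorem}[Landsberg~\cite{L}, see {\cite[\S4]{DM}}] \label{toeplitz}
For $-d \leq a \leq d$, let $S_a$ be the $(d+1) \times (d+1)$ matrix whose $(i,j)$ entry is one if $i = j + a$, and zero otherwise. Then $\sum_a K_a \otimes S_a$ is invertible.
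\end{theorem}

Let $P$ be the polynomial ring in $d$ disjoint groups of variables $\theta^{(1)}, \ldots, \theta^{(d)}$. Our matrix is the Kronecker product
$$ M = K(\theta^{(1)}) \otimes \cdots \otimes K(\theta^{(d)}) . $$
Its entries are forms of degree $d$. It has size $N^d$ and rank $\binom{2d}{d}^d$.

\subsection{Proof of the bilinear result}

We use the following lower bound on inner rank. Its proof bounds the number of generators of a submodule by the dimension of the kernel of one element. That argument is familiar from the study of Dilworth numbers of Artinian rings~\cite{W}.

\begin{lemma} \label{module}
Let $A$ be an $n \times n$ matrix over $P$, and let $Q$ be a $P$-module of finite dimension over $k$. Suppose that $g \in P$ annihilates the image of $A : Q^n \to Q^n$. Then
$$ \dim_k A(Q^n) \leq \inn(A) \cdot \dim_k \ker (g : Q \to Q) . $$
\end{lemma}

\begin{proof}
Write $A = XY$, where $X$ has $q = \inn(A)$ columns. Then $Q' = Y(Q^n)$ is a submodule of $Q^q$. The map $X$ sends $Q'$ onto $A(Q^n)$, and it sends $gQ'$ to zero. Hence $\dim A(Q^n) \leq \dim Q'/gQ'$. Since $Q'$ has finite dimension, the right side equals the dimension of the kernel of $g$ on $Q'$. That kernel is contained in the kernel of $g$ on $Q^q$.
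\end{proof}

\begin{proof}[Proof of Theorem~\ref{bilinear}]
Set
$$ B = k[\epsilon_1, \ldots, \epsilon_d]/(\epsilon_1^2, \ldots, \epsilon_d^2), \qquad V = (k^{d+1})^{\otimes d}, \qquad Q = B \otimes V . $$
Let the variable $\theta^{(h)}_a$ act on $Q$ as $\epsilon_h \otimes S_a^{(h)}$, where $S_a^{(h)}$ applies $S_a$ to the $h$th factor of $V$. Operators from different groups commute. Two operators from the same group have product zero in either order. Hence $Q$ is a $P$-module.

Let $A = M \otimes I_e$ and $n = e N^d$. After reordering the tensor factors, $A$ acts on $Q^n = B \otimes V^n$ as
$$ \epsilon_1 \cdots \epsilon_d \otimes \Big( \sum_a K_a \otimes S_a \Big)^{\otimes d} \otimes I_e . $$
By Theorem~\ref{toeplitz}, its image is $\epsilon_1 \cdots \epsilon_d \otimes V^n$. The image has dimension $e N^d \dim V$, and every variable annihilates it.

Take $g = \theta^{(1)}_0 + \cdots + \theta^{(d)}_0$. Since $S_0$ is the identity, $g$ acts as $(\epsilon_1 + \cdots + \epsilon_d) \otimes I$. We can identify $B$ with the $d$th tensor power of the standard representation of $\mathfrak{sl}_2$, so that $\epsilon_1 + \cdots + \epsilon_d$ is the raising operator. The dimension of its kernel is the number of irreducible summands. This equals the dimension of the weight space of weight zero or one, according to the parity of $d$, which is $\binom{d}{\lfloor d/2 \rfloor}$.

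Now apply Lemma~\ref{module}, cancel $\dim V$, and use $\binom{d}{\lfloor d/2 \rfloor} \leq 2^d / \sqrt{d}$. We obtain
$$ \inn(A) \geq e \sqrt{d} \left( \frac{N}{2} \right)^d = e \sqrt{d} \, \binom{2d}{d}^d \left( 1 - \frac{1}{2d+2} \right)^d . $$
The last factor is at least $\frac12$ by Bernoulli's inequality, and $\rank(A) = e \binom{2d}{d}^d$.
\end{proof}

\section{Divisions by integers} \label{integers}

For a polynomial with integer coefficients, we can ask for a circuit whose constants are integers as well. Write $L_R$ for division-free complexity with constants from a commutative ring $R$. Passing from $\Z$ to $\Z[1/p]$ allows divisions by the prime $p$, and nothing more. The descent of asymptotic tensor rank from fields to rings is studied in~\cite{Sh}. For a single cubic form, the construction of Section~\ref{polys} shows that descent can cost an unbounded factor.

\begin{proposition} \label{integer}
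For every prime $p$ and every $C > 0$, there is a non-zero cubic form $H$ with integer coefficients such that $L_{\Z}(H) \geq C \cdot L_{\Z[1/p]}(H)$.
\end{proposition}

\begin{proof}
Take $\ell \geq 9C$ and $E = 12 \ell^2$. Choose the vectors $w_{i,\gamma}$ over the field $\mathbb{F}_p$ by Lemma~\ref{choice}, and lift their entries to integers. Then~\eqref{deff} defines a polynomial $f$ over $\Z$. Let $H$ be the cubic form obtained by substituting $t = p$.

The circuit of Proposition~\ref{upper} has integer constants, and the identities in its proof hold over $\Z$. After the substitution $t = p$ it computes $p^{\ell-1} H$. Hence $L_{\Z[1/p]}(H) \leq \frac32 r$. On the other hand, $H$ is congruent to $F$ modulo $p$. Reducing an integer circuit for $H$ modulo $p$ and applying Proposition~\ref{lower} gives
$$ L_{\Z}(H) \geq L_{\mathbb{F}_p}(F) \geq \frac{\ell r}{6} \geq C \cdot \frac{3r}{2} . \qedhere $$
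\end{proof}

We end with two questions that our methods leave open. The first concerns the size of the saving. Theorem~\ref{main} is optimal in terms of the degree, up to a constant factor, but our circuits are very long compared to their degree. Can divisions reduce the complexity of a polynomial from $s^{1+c}$ to $s$, for some fixed $c > 0$? Corollary~\ref{length} gives only the factor $\log s / \log \log s$, and our argument gives no separation when additions and scalar multiplications are also counted. The second question concerns matrices of forms of degree $d$. By Theorem~\ref{bilinear} and~\cite{EGOW}, the supremum of the ratio of inner rank to rank, in the limit of many copies, lies between $\sqrt{d}/2$ and $d+1$. What is its order of growth?

\begin{small}
\begin{thebibliography}{99}

\bibitem{AFT} B.~Alexeev, M.~Forbes and J.~Tsimerman, {\em Tensor rank: some lower and upper bounds}, IEEE Conference on Computational Complexity (2011).

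\bibitem{BCRL} D.~Bini, M.~Capovani, F.~Romani and G.~Lotti, {\em $O(n^{2.7799})$ complexity for $n \times n$ approximate matrix multiplication}, Inform. Process. Lett. 8 (1979).

\bibitem{Bu} P.~B\"urgisser, {\em The complexity of factors of multivariate polynomials}, Found. Comput. Math. 4 (2004).

\bibitem{BCS} P.~B\"urgisser, M.~Clausen and M.~A.~Shokrollahi, {\em Algebraic Complexity Theory}, Springer (1997).

\bibitem{DM} H.~Derksen and V.~Makam, {\em On non-commutative rank and tensor rank}, arXiv:1606.06701.

\bibitem{DJPS} P.~Dutta, G.~Jindal, A.~Pandey and A.~Sinhababu, {\em Arithmetic circuit complexity of division and truncation}, Computational Complexity Conference (2021).

\bibitem{EGOW} K.~Efremenko, A.~Garg, R.~Oliveira and A.~Wigderson, {\em Barriers for rank methods in arithmetic complexity}, Innovations in Theoretical Computer Science (2018).

\bibitem{FGK} S.~Fomin, D.~Grigoriev and G.~Koshevoy, {\em Subtraction-free complexity, cluster transformations, and spanning trees}, Found. Comput. Math. 16 (2016).

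\bibitem{G} D.~Yu.~Grigoriev, {\em Multiplicative complexity of a bilinear form over a commutative ring}, Mathematical Foundations of Computer Science, Lecture Notes in Comput. Sci. 118 (1981).

\bibitem{K} E.~Kaltofen, {\em Factorization of polynomials given by straight-line programs}, in Randomness and Computation, JAI Press (1989).

\bibitem{KV} E.~Kaltofen and G.~Villard, {\em On the complexity of computing determinants}, Comput. Complexity 13 (2004).

\bibitem{Ku} H.~T.~Kung, {\em On computing reciprocals of power series}, Numer. Math. 22 (1974).

\bibitem{L} J.~M.~Landsberg, {\em Nontriviality of equations and explicit tensors in $\mathbb{C}^m \otimes \mathbb{C}^m \otimes \mathbb{C}^m$ of border rank at least $2m-2$}, J. Pure Appl. Algebra 219 (2015).

\bibitem{LS} R.~J.~Lipton and L.~J.~Stockmeyer, {\em Evaluation of polynomials with super-preconditioning}, J. Comput. System Sci. 16 (1978).

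\bibitem{P} V.~Ya.~Pan, {\em Methods of computing values of polynomials}, Russian Math. Surveys 21 (1966).

\bibitem{PS} M.~S.~Paterson and L.~J.~Stockmeyer, {\em On the number of nonscalar multiplications necessary to evaluate polynomials}, SIAM J. Comput. 2 (1973).

\bibitem{Sch} A.~Sch\"onhage, {\em Partial and total matrix multiplication}, SIAM J. Comput. 10 (1981).

\bibitem{Sh} K.~Sheshadri, {\em Coefficient-space computation and arithmetic tensor complexity: deterministic algorithms, integral descent, and smoothability}, arXiv:2612.00999.

\bibitem{Si} M.~Sieveking, {\em An algorithm for division of powerseries}, Computing 10 (1972).

\bibitem{Sp} Y.~Spiizer, {\em Partial homogenization and the structure of optimal algebraic algorithms}, arXiv:2611.23622.

\bibitem{S} V.~Strassen, {\em Vermeidung von Divisionen}, J. Reine Angew. Math. 264 (1973).

\bibitem{W} J.~Watanabe, {\em The Dilworth number of Artinian rings and finite posets with rank function}, Adv. Stud. Pure Math. 11 (1987).

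\end{thebibliography}
\end{small}

\end{document}
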